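\documentclass{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\M}{\mathbf M}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1.} #2\par\noindent}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}

\title{The multiplicity at infinity of stable solutions to the\\ Allen--Cahn equation with bounded energy density in $\R^n$}
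\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textsc{Abstract.} We determine, in every dimension, the multiplicities with which a stable solution $u:\R^n\to(-1,1)$ to the Allen--Cahn equation with bounded energy density can approach a minimal cone at infinity. A nonflat cone always has multiplicity one. A hyperplane occurs with multiplicity $Q\ge2$ if and only if $n\ge(2Q-1)^2+2$. For $n\ge4$ the same holds for solutions of finite Morse index.

\tableofcontents

\section{Introduction}

\subsection{Stable solutions and their blow-downs}

Let $W(s)=\frac14(1-s^2)^2$. We study entire solutions $u:\R^n\to(-1,1)$ of the Allen--Cahn equation
\begin{equation}\label{AC}
\Delta u=W'(u),
\end{equation}
whose energy density is $E=\frac12|\nabla u|^2+W(u)$. A solution is \emph{stable} in an open set if
\[
\int|\nabla\psi|^2+W''(u)\psi^2\ge0
\]
for all Lipschitz $\psi$ with compact support in that set. A solution of finite Morse index is stable outside a ball. The basic stable solutions are $\phi(e\cdot x-s_0)$, where $|e|=1$ and $\phi(t)=\tanh(t/\sqrt2)$. We call them \emph{one-dimensional}.

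Put $m=n-1$ and $\sigma=\int_\R\phi'^2=2\sqrt2/3$, and let $\omega_m$ be the volume of the unit ball of $\R^m$. The ratio
\[
\M_r(x)=\frac1{\sigma\omega_mr^m}\int_{B_r(x)}E
\]
is nondecreasing in $r$, and its limit $\M_\infty$ does not depend on $x$. The solution has \emph{bounded energy density} if $\M_\infty<\infty$. In that case the energies of the rescalings $u(R\,\cdot)$ concentrate, along sequences $R\to\infty$, on minimal cones with integer multiplicity. These are the \emph{blow-downs} of $u$. The multiplicity counts the transition layers that collapse onto the cone, and minimal surface theory puts no restriction on it.

\subsection{The classification problem}

The following is known.
\begin{itemize}
\item Stable solutions with bounded energy density are one-dimensional for $n\le3$ \cite{GG98,AC00,AAC01}. Florit-Simon and Serra \cite{FSS25} proved this for $n=4$, and Florit-Simon \cite{FS26} extended their theorem to finite Morse index.
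\item Liu, Luo, Wang, Wei, Wei and Wu \cite{L26b} reached all $n\le7$. For $4\le n\le10$ they also showed that finite index and bounded energy density force every blow-down to have multiplicity one.
\item For stable solutions, the density assumption was removed for $n=3$ in \cite{L26a,CFFFS26} and for $n\le7$ by OpenAI \cite{OAI26}. Long and Zou \cite{LZ26} showed that it follows from finite index when $4\le n\le9$.
\item For $n\ge8$ there are stable solutions asymptotic to singular cones \cite{PW13}. Solutions with two logarithmically diverging layers were built by Agudelo, del Pino and Wei \cite{AdPW16}. They account for the restriction $n\le10$ in the regularity theory of Wang and Wei \cite{WW19}.
\end{itemize}
From dimension eleven on, neighboring layers of a stable solution need not satisfy curvature estimates. To our knowledge, no bound on the multiplicity was known in that range.

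\subsection{Main results}

\begin{theorem}[\textbf{Main result: multiplicity at infinity}]\label{main}
Let $n\ge4$, and let $u:\R^n\to(-1,1)$ be a solution of \eqref{AC} with bounded energy density which is stable outside a ball. Then exactly one of the following holds.
\begin{enumerate}
\item[(i)] $u$ is one-dimensional.
\item[(ii)] $n\ge8$, and every blow-down of $u$ is a singular minimal cone of multiplicity one.
\item[(iii)] $u$ has a unique blow-down, which is a hyperplane of multiplicity $Q\ge2$, and
\[
n\ge(2Q-1)^2+2.
\]
\end{enumerate}
\end{theorem}

The inequality in (iii) is optimal for every $Q$, including the case of equality.

\begin{theorem}[\textbf{Existence}]\label{exist}
Let $Q\ge2$ and $n\ge(2Q-1)^2+2$. There is a solution of \eqref{AC}, stable in all of $\R^n$, whose blow-down is $\{x_n=0\}$ with multiplicity $Q$. Its zero set consists of $Q$ radial graphs
\[
x_n=\tfrac{2\al-Q-1}{\sqrt2}\log(1+|x'|)+O(1),\qquad \al=1,\dots,Q.
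\]
\end{theorem}

Thus the multiplicities that occur in $\R^n$ are exactly the integers $1\le Q\le\frac12(1+\sqrt{n-2})$. Two, three and four layers first appear in dimensions $11$, $27$ and $51$.

\begin{remark}
For $n\le10$, Theorem \ref{main} recovers the classification results of \cite{FSS25} and \cite{L26b} for the quartic potential; \cite{L26b} allows more general potentials. The new content lies in the range $n\ge11$. The case $Q=2$ of Theorem \ref{exist} is essentially known, see \cite{AdPW16,WW19}. The finite index statement fails for $n=3$ \cite{dPKW13}.
\end{remark}

\begin{remark}
We do not remove the assumption $\M_\infty<\infty$. It is superfluous for $n\le9$ by \cite{LZ26}, and we do not know whether it is superfluous for $n\ge10$.
\end{remark}

\begin{remark}
Several ideas come from earlier work. Tangential stability is due to Tonegawa \cite{Ton05}, and its use to count bad balls is from \cite{FSS25}. The defect $P$ and the positive functions in the proof of Lemma \ref{defect} are taken from \cite{OAI26}, as presented in \cite{LZ26}. Harmonic approximation of stable layers with an induction on the multiplicity, and the comparison of spherical averages with Hardy's inequality, are used in \cite{L26b}. Turning the gap between layers into a positive Jacobi field follows \cite{CM20}. The gluing in Section \ref{sec:exist} is of the type developed in \cite{dPKW08,AdPW16}.
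\end{remark}

\section{Previous results from the literature}

Until the end of Section \ref{sec:count}, $u$ is a fixed solution as in Theorem \ref{main}, stable outside $B_{R_0}$. Constants may depend on $u$, but not on centers or radii. We write $x=(x',x_n)$, use primes for objects in $\R^m$, and put $u_n=\partial_nu$. Let
\[
\Sigma=\{u=0\},\qquad d=\dist(\cdot,\Sigma).
\]
The first two statements hold for every entire solution with values in $(-1,1)$.

\begin{lemma}[\textbf{Modica's inequality and monotonicity, \cite{Mod85,Mod89}}]\label{modica}
We have $|\nabla u|^2\le2W(u)$, and $\M_r(x)$ is nondecreasing in $r$.
\end{lemma}

\begin{lemma}[\textbf{Exponential decay}]\label{decay}
For every $\lambda<\sqrt2$ we have $1-u^2\le C_\lambda e^{-\lambda d}$.
\end{lemma}

This is standard. If $u>0$ in $B_r(x)$, comparison with translates of a compactly supported subsolution gives $u\ge1-\eps$ in $B_{r-C(\eps)}(x)$. There $\Delta(1-u)\ge(2-3\eps)(1-u)$, and one uses a radial barrier. In particular $\Sigma\ne\emptyset$, and we assume $0\in\Sigma$.

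\begin{theorem}[\textbf{Limit varifolds, \cite{HT00,TW12}}]\label{limits}
Let $x_k\in\R^n$ and $r_k\to\infty$. Along a subsequence, the measures $\sigma^{-1}r_kE(x_k+r_ky)\,dy$ converge to the weight $\|V\|$ of a stationary integral $m$-varifold $V$, and $(\Sigma-x_k)/r_k\to\spt V$ locally in Hausdorff distance. Outside a closed set $\sing V$ of dimension at most $\max\{n-8,0\}$, the support is a smooth, embedded, two-sided, stable minimal hypersurface $\reg V$. The multiplicity is constant on each of its components. If $x_k=0$, then $V$ is a cone of density $\M_\infty$.
\end{theorem}

The unstable ball shrinks to at most one point, which has zero capacity since $m\ge3$. We call $V$ the \emph{limit at scale $r_k$} around $x_k$.

\begin{theorem}[\textbf{Stable minimal hypersurfaces, \cite{SS81,Sim68}}]\label{SS}
Let $V$ be as in Theorem \ref{limits}. If $\sup_{\spt V\cap B_r}|x_n|=o(r)$ as $r\to\infty$, then $V$ is a finite union of horizontal hyperplanes. If $V$ is a cone and $n\le7$, its support is a hyperplane.
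\end{theorem}

The first assertion is the Schoen--Simon sheeting theorem, applied on arbitrarily large balls.

\begin{theorem}[\textbf{Two classification results, \cite{Wan17,GG98}}]\label{class}
A solution $u:\R^n\to(-1,1)$ is one-dimensional if $\M_\infty=1$. The same holds if $n=2$ and $u$ is stable.
\end{theorem}

\begin{lemma}[\textbf{Tangential stability, \cite{Ton05}}]\label{tang}
Where $\nabla'u\ne0$, let $\cA^2=\sum_\tau|D^2u\,\tau|^2$, the sum running over an orthonormal basis of $\{e_n,\nabla u\}^\perp$. Put $\cA=0$ elsewhere. If $u$ is stable near the compact support of $\eta$, then $\int\cA^2\eta^2\le\int|\nabla'u|^2|\nabla\eta|^2$.
\end{lemma}

\section{The core of the proof}

\subsection{Reduction to three propositions}

\begin{proposition}[\textbf{Flat blow-downs are unique}]\label{unique}
Suppose that some blow-down is supported in a hyperplane. Then, after a rotation,
\begin{equation}\label{height}
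\Sigma\subset\{|x_n|\le C(1+|x|)^{1/4}\}.
\end{equation}
\end{proposition}

\begin{proposition}[\textbf{Multiplicity forces flatness}]\label{nonflat}
Suppose that some blow-down has multiplicity at least two on a component of its regular part. Then some blow-down is supported in a hyperplane.
\end{proposition}

\begin{proposition}[\textbf{Number of layers}]\label{count}
Suppose that \eqref{height} holds and $Q=\M_\infty\ge2$. Then $4Q(Q-1)\le m-2$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
If no blow-down is supported in a hyperplane, Proposition \ref{nonflat} and Theorem \ref{SS} give (ii). Otherwise \eqref{height} holds, so every blow-down is $\{x_n=0\}$ with the integer multiplicity $Q=\M_\infty\geq1$. If $Q=1$, Theorem \ref{class} gives (i). If $Q\ge2$, Proposition \ref{count} gives (iii).
\end{proof}

\subsection{The origin of the threshold}

Formally, $Q$ almost horizontal layers $f_1<\dots<f_Q$ solve the Toda system
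\begin{equation}\label{toda}
\Delta f_\al=a_{\al-1}-a_\al,\qquad a_\al=12\sqrt2\,e^{-\sqrt2(f_{\al+1}-f_\al)},\qquad a_0=a_Q=0,
\end{equation}
and stability becomes
\begin{equation}\label{todastab}
\sqrt2\sum_{\al=1}^{Q-1}\int a_\al(\eta_\al+\eta_{\al+1})^2\le\sum_{\al=1}^Q\int|\nabla\eta_\al|^2.
\end{equation}
Put
\[
b_\al=\al(Q-\al),\qquad c_\al=\binom{Q-1}{\al-1}.
\]
The system has a scale-invariant solution with $\sqrt2a_\al=(m-2)b_\al|x'|^{-2}$. By Hardy's inequality and the next lemma, it is stable exactly when $Q(Q-1)(m-2)\le(m-2)^2/4$.

\begin{lemma}\label{binom}
For $\eta\in\R^Q$ we have $\sum_{\al=1}^{Q-1}b_\al(\eta_\al+\eta_{\al+1})^2\le Q(Q-1)\sum_{\al=1}^Q\eta_\al^2$, with equality for $\eta_\al=c_\al$.
\end{lemma}

\begin{proof}
Sum the inequalities $b_\al(\eta_\al+\eta_{\al+1})^2\le Q(Q-\al)\eta_\al^2+Q\al\,\eta_{\al+1}^2$. They are equalities when $\al\eta_{\al+1}=(Q-\al)\eta_\al$.
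\end{proof}

\subsection{Overview of the argument}

In high dimensions we cannot exclude a \emph{bad set}, where layers come within bounded distance of each other or merge. We show instead that it is negligible. Stability allows only $O(R^{m-2})$ bad unit balls in $B_R$. An inequality comparing the flatness at three scales shows that, near a smooth limit, all other zeros have almost the right normal (Section \ref{sec:flat}).

Over a nonflat cone, the gaps between layers approach positive Jacobi supersolutions. These decay at infinity, whereas stability forces the gaps to grow (Section \ref{sec:nonflat}).

Over a hyperplane, we derive averaged forms of \eqref{toda} and \eqref{todastab}, with their sharp constants, from two exact identities. No pointwise expansion of the interaction is needed (Section \ref{sec:count}). Section \ref{sec:exist} proves Theorem \ref{exist}.

\section{Key preliminary results}

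\subsection{The defect}

Write $u=\phi(z)$, and set
\[
v=1-u^2,\qquad P=1-|\nabla z|^2,\qquad \Pi=v^3P,\qquad \xi=W(u)-\tfrac12|\nabla u|^2.
\]
Modica's inequality says that $0\le P\le1$. One computes
\[
\nabla u=\tfrac1{\sqrt2}v\nabla z,\qquad \Delta z=-\sqrt2\,uP,\qquad \xi=\tfrac14v^2P,\qquad \tfrac14v^2\le E\le\tfrac12v^2.
\]
The operator $J=\Delta-W''(u)=\Delta-2+3v$ satisfies $Jv=v^2P$ and $J(v\,\partial_ez)=0$. This gives the two identities announced above:
\begin{gather}
\int|\nabla(v\eta)|^2+W''(u)(v\eta)^2=\int v^2|\nabla\eta|^2-\Pi\eta^2,\label{ground}\\
\dv(v^2\nabla z_n)=-\Pi z_n.\label{zn}
\end{gather}

\begin{lemma}[\textbf{Pointwise estimates}]\label{defect}\leavevmode
\begin{enumerate}
\item[(a)] For every unit vector $e$, $|\nabla\partial_ez|\le C(1-|\partial_ez|)$. Moreover $|\nabla P|+|D^2z|^2\le CP$.
\item[(b)] If $y$ is a zero nearest to $x$, then $\Pi(x)\le Ce^{-d(x)}P(y)$.
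\item[(c)] If $x,y\in\Sigma$ and $\nabla z(x)\cdot\nabla z(y)\le0$, then $P(y)\ge c_\lambda e^{-\lambda|x-y|}$ for every $\lambda>\sqrt2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w=v(1-\partial_ez)\ge0$. Since $0\le vP\le2w$, the right side of
\[
(-\Delta+2)w=3vw-v^2P
\]
lies between $0$ and $3w$. Harnack's inequality and the gradient estimate give $|\nabla w|\le Cw$. As $|\nabla\log v|\le\sqrt2$, and $e$ may be replaced by $-e$, the first bound in (a) follows.

At a point where $\nabla z\ne0$, let $\nu=\nabla z/|\nabla z|$. The choice $e=\nu$ gives $|D^2z\,\nu|\le CP$, hence $|\nabla P|\le CP$. The choice $e=\nu\cos t+\tau\sin t$, with $\tau\perp\nu$ and $t=\sqrt P$, gives $|D^2z\,\tau|\le C\sqrt P$. Where $\nabla z=0$ we have $P=1$ and both bounds are clear.

For $\lambda>\sqrt2$, the function $e^{-\lambda|\cdot-x|}$ is a subsolution of $-\Delta+2$ outside a ball of fixed radius. By comparison and Harnack's inequality, $w(x)\le C_\lambda e^{\lambda|x-y|}w(y)$ for all $x,y$. For $y\in\Sigma$, choose $e$ with $\partial_ez(y)=|\nabla z(y)|$, so that $w(y)\le P(y)$. Then (b) follows from $\Pi\le2v^2w$ and Lemma \ref{decay}, and (c) follows from $w(x)\ge1$.
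\end{proof}

By (a), $P$ and $1-z_n^2$ change by at most a factor $e^{Cr}$ over distance $r$. Where $|\nabla z|\ge\frac12$, the level sets of $u$ are smooth at a uniform scale, with mean curvature
\begin{equation}\label{meancurv}
\dv\frac{\nabla z}{|\nabla z|}=-\frac{\sqrt2\,uP}{|\nabla z|}+\frac{\nabla z\cdot\nabla P}{2|\nabla z|^3}=O(P).
\end{equation}
Consider such a piece of $\{u=s\}$, with $|s|\le\frac12$. The integrals of $P$ and $1-z_n^2$ over it are then controlled by those of $\Pi$ and $v^2(1-z_n^2)$ over its unit neighborhood. We use this without further comment.

\subsection{The bad set}

Let $\cN(A)$ be the number of cubes of the unit lattice that meet $A$. For $0<p<\frac12$ put
\[
\cZ_p=\{x\in\Sigma:P(x)\ge p\}\cup B_{R_0},\qquad \Sigma^*=\{x\in\Sigma:P(x)<\tfrac12\}.
\]

\begin{lemma}[\textbf{Counting estimates}]\label{counting}
Let $x\in\Sigma$, $R\ge1$, $L\ge0$ and $B=B_R(x)$. Then
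\begin{gather}
cR^m\le\cN(\Sigma\cap B)\le CR^m,\qquad \int_B\Pi+p\,\cN(\cZ_p\cap B)\le CR^{m-2},\label{cnt}\\
\int_{B\cap\{d\ge L\}}(1+d^2)E\le Ce^{-L}R^m,\qquad \int_{B\cap\{d\ge L\}}\Pi\le Ce^{-L/2}R^{m-2}.\label{tail}
\end{gather}
In Theorem \ref{limits}, the area measures of $(\Sigma^*-x_k)/r_k$ also converge to $\|V\|$.
\end{lemma}

\begin{proof}
A unit ball centered on $\Sigma$ has energy at least $c$, which gives the upper bound for $\cN(\Sigma\cap B)$. The lower bound follows from monotonicity and $E\le Ce^{-2d}$.

Use in \eqref{ground} a cutoff at scale $R$, multiplied by a fixed cutoff vanishing near $B_{R_0}$. This gives $\int_B\Pi\le C(R^{m-2}+1)$. By Lemma \ref{defect}(a), the sum of $\sup P$ over the cubes meeting $\Sigma\cap B$ obeys the same bound, and \eqref{cnt} follows. To obtain \eqref{tail}, assign each point to the cube of a nearest zero, and use Lemmas \ref{decay} and \ref{defect}(b).

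For the last claim, fix $L$ large and then $p$ small. In the $2L$-ball around any point of $\Sigma\setminus\cZ_p$, $u$ is as close as we wish in $C^1$ to a one-dimensional solution. So the energy within distance $L$ of these zeros is nearly $\sigma$ times their area. The remaining energy and area are negligible by \eqref{cnt} and \eqref{tail}.
\end{proof}

\subsection{Consequences of flatness}

The stress tensor $S=E\,\mathrm{Id}-\nabla u\otimes\nabla u$ is divergence free. Its eigenvalues are $E$, with multiplicity $m$, and $\xi\in[0,E]$. For compactly supported $\psi$,
\begin{equation}\label{green}
\int\psi\,S:D^2\Psi=\int\Psi\,S:D^2\psi.
\end{equation}

\begin{lemma}[\textbf{Mean value inequality}]\label{mvi}
If $\Psi\ge0$ is convex and $\rho\ge1$, then $\int_{B_1(x)}\Psi E\le\rho^{-m}\int_{B_\rho(x)}\Psi E$.
\end{lemma}

\begin{proof}
Let $r=|\cdot-x|$ and $\gamma=(\min\{1,r^{-m}\}-\rho^{-m})_+$. Take $\psi\ge0$ radial and supported in $\overline{B_\rho(x)}$, with $\psi'=-r\gamma$. Since $\gamma'\le0$,
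\[
S:D^2\psi\le-E(m\gamma+r\gamma')=mE\big(\rho^{-m}\mathbf 1_{B_\rho(x)}-\mathbf 1_{B_1(x)}\big).
\]
The left side of \eqref{green} is nonnegative, and the claim follows.
\end{proof}

\begin{lemma}[\textbf{Height controls tilt and bad balls}]\label{flatest}
Let $x\in\Sigma$ and $1/R\le\delta\le1$, and suppose that $|y_n-x_n|\le\delta R$ for all $y\in\Sigma\cap B_R(x)$. Then
\[
\int_{B_{R/2}(x)}v^2(1-z_n^2)\le C\delta^2R^m,\qquad \int_{B_{R/4}(x)}\cA^2\le C(1+\delta^2R^{m-2}).
\]
With $e_n$ and $p$ fixed, we also have $\cN(\cZ_p\cap B_{R/8}(x))\le C_p(1+\delta^2R^{m-2})$.
\end{lemma}

\begin{proof}
In $B_{3R/4}(x)$ we have $|y_n-x_n|\le\delta R+3d(y)$. Also $v^2(1-z_n^2)\le4(\xi+|\nabla'u|^2)=4S_{nn}$. The first estimate is therefore \eqref{green} with $\Psi=(y_n-x_n)^2$, combined with \eqref{tail}. The second follows from Lemma \ref{tang}.

For the third, it suffices to show that $\int_{B_1(y)}\cA^2\ge c_p>0$ for all $y\in\cZ_p$ with $|y|$ large. If this fails, translates of $u$ converge to a stable solution with $u(0)=0$, $P(0)\ge p$ and $\cA=0$ in $B_1$. Then either $\nabla'u$ vanishes in $B_1$, or it has constant direction in some open set. By unique continuation for the derivatives, the limit depends on at most two variables. Theorem \ref{class} now gives $P=0$, a contradiction.
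\end{proof}

\section{Improvement of flatness and graphical decomposition}\label{sec:flat}

For $x\in\Sigma$ define the flatness
\[
\beta(x,r)=\min_{|e|=1}\ \sup_{y\in\Sigma\cap B_r(x)}\frac{|e\cdot(y-x)|}{r}.
\]
We need the following comparison of directions, valid for $r$ large:
\begin{equation}\label{rot}
\text{if $\Sigma\cap B_r(x)$ lies within $br$ of both $x+e^\perp$ and $x+\tilde e^\perp$, then }\min_\pm|e\pm\tilde e|\le Cb.
\end{equation}
Indeed, otherwise $\Sigma\cap B_r(x)$ lies within $\kappa r$ of an $(m-1)$-plane, with $\kappa$ a small constant. Covering it by $C\kappa^{1-m}$ balls of radius $\kappa r$ contradicts the first part of \eqref{cnt}.

\subsection{An inequality between three scales}

Flatness need not improve at smaller scales, since parallel layers look less flat as one zooms in. The next inequality takes this into account.

\begin{proposition}[\textbf{Three scales}]\label{three}
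There is $C_0=C_0(n)$ with the following property. For each $\theta\in(0,\frac1{100})$ there are $\delta_0>0$ and $C_1$ such that, if $x\in\Sigma$ and $\beta(x,R)\le\delta_0$, then
\[
\beta(x,\theta R)\le C_0\theta\big(\beta(x,R)+\beta(x,\theta^2R)\big)+C_1/R.
\]
\end{proposition}

\begin{proof}
Suppose that the inequality fails along a sequence with $\delta=\beta(x,R)\to0$ and $C_1\to\infty$. Since $\theta\beta(x,\theta R)\le\delta$, we have $\delta R\to\infty$. Choose coordinates in which $x=0$ and $e_n$ is the optimal direction at scale $R$, and write $\beta(r)=\beta(0,r)$. We work in the cylinder $D\times(-\frac R8,\frac R8)$, where $D=B'_{R/8}$. There $\{|u|\le\frac12\}$ is within bounded distance of $\Sigma$, so it lies in $\{|x_n|\le2\delta R\}$.

\step1{A graphical piece with small boundary.}
Let $Y=\{|u|\le\frac12,\ 0.8\le|z_n|\le0.9\}$. We claim that $|D^2z|\le C(\cA+P)$ on $Y$. This is clear where $\nabla'u=0$, since there $P\ge0.19$. Elsewhere $\cA$ controls $D^2z\,\tau$ for $\tau\perp e_n,\nabla z$, while $D^2z\,\nabla z$ and $\Delta z$ are $O(P)$. These determine all entries of $D^2z$.

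By Lemma \ref{flatest}, $|Y|\le C\delta^2R^m$. Since $m\ge3$,
\[
\int_Y|D^2z|\le C\delta R^{m/2}(1+\delta^2R^{m-2})^{1/2}+CR^{m-2}=o(\delta R^{m-1}).
\]
By the coarea formula and Sard's theorem for the map $(u,|z_n|)$, there is a regular value $(s,t)\in[-\frac12,\frac12]\times[0.8,0.9]$ such that
\[
M=\{u=s,\ |z_n|>t\}\quad\text{satisfies}\quad\cH^{m-1}(\partial M)=o(\delta R^{m-1}).
\]
Here $\partial M$ is taken inside the cylinder. Locally $M$ is a graph of slope at most $1$. The integrals over $M$ of its absolute mean curvature and of its squared slope are $O(R^{m-2})$ and $O(\delta^2R^m)$, respectively.

\step2{Harmonic approximation.}
Let $j(x')$ be the number of points of $M$ over $x'$. Orienting $M$ upward and projecting gives $|Dj|(D)\le\cH^{m-1}(\partial M)$. By Poincar\'e's inequality, $\int_D|j-q|=o(R^m)$ for an integer $q$. The area bound shows that $q\le C$, so we may take $q$ constant along the sequence.

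Let $\Gamma'$ be the projection of $\partial M$. On $\{j=q\}\setminus\Gamma'$, let $f_1<\dots<f_q$ be the heights of the points of $M$, and put $f_i=0$ elsewhere. Off the relatively closed set $\Gamma'$, the function $f_i$ and the field $X_i=\nabla f_i/\sqrt{1+|\nabla f_i|^2}$ are smooth and bounded, with bounded derivatives. So both are of bounded variation, and
\[
|Df_i-X_i\,dx'|(D)\le C\delta R\,\cH^{m-1}(\Gamma')+C\delta^2R^m=o(\delta R^m),
\]
\[
|\dv X_i|(D)\le CR^{m-2}+C\cH^{m-1}(\Gamma')=o(\delta R^{m-1}).
\]
Also $\int_D|X_i|\le C\delta R^m$. Hence the functions $f_i(R\,\cdot)/(\delta R)$ are bounded in $BV\cap L^\infty(B'_{1/8})$. Along a subsequence they converge in $L^1$ to harmonic functions $F_1\le\dots\le F_q$, with $|F_i|\le2$.

\step3{From $L^1$ to $L^\infty$.}
At most $C\delta^2R^m$ unit cubes contain a zero where $1-z_n^2$ exceeds a small fixed constant. Every other zero in the cylinder, away from its lateral boundary, is within bounded distance of a piece of $M$ of diameter at most $1$ and area at least $c$. In particular $q\ge1$, by \eqref{cnt}.

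Let $\ell$ be affine with $F_q\le\ell$ in $B'_{5\theta}$, let $\kappa>0$, and put
\[
\Psi=\big(x_n-\delta R(\ell(x'/R)+\kappa)\big)_+.
\]
By Step 2, the part of $M$ over $B'_{5\theta R}$ above the height $\delta R(\ell+\kappa/2)$ has area $o(R^m)$. Thus $\cN(\Sigma\cap B_{4\theta R}\cap\{\Psi>0\})=o(R^m)$. The function $\Psi$ is $2$-Lipschitz, and at most $C\delta R$ on $\Sigma\cap B_{4\theta R}$. Assigning each point to a nearest zero, we get
\[
\int_{B_{2\theta R}}\Psi E\le C\delta R\cdot o(R^m)+CR^m=o(\delta R^{m+1}).
\]
Lemma \ref{mvi} with $\rho=\theta R$ gives $\Psi=o(\delta R)$ on $\Sigma\cap B_{\theta R}$. As $\kappa$ is arbitrary, $x_n\le\delta R(\ell(x'/R)+o(1))$ there. The same argument applies from below.

\step4{Conclusion.}
Let $a=F_q(0)-F_1(0)$, and let $\ell$ be the affine Taylor polynomial of $F_1$ at $0$. Harnack's inequality for $F_q-F_1$ gives $|F_i-\ell|\le C(n)(\theta^2+a)$ in $B'_{5\theta}$. By Step 3, and since $0\in\Sigma$,
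\[
\beta(\theta R)\le C(n)\,\delta\,(\theta+a/\theta)+o(\delta).
\]
By \eqref{rot}, the optimal direction at scale $\theta^2R$ tends to $\pm e_n$. Therefore $f_q-f_1\le3\theta^2R\,\beta(\theta^2R)+C$ in $B'_{\theta^2R/2}$. Averaging gives $a\delta\le3\theta^2\beta(\theta^2R)+o(\delta)$. The two inequalities contradict our assumption if $C_0$ is large.
\end{proof}

From now on we fix $\theta$ with $C_0\theta^{1/4}\le\frac14$.

\subsection{Uniqueness of flat blow-downs -- Proof of Proposition \ref{unique}}

\begin{proof}
Write $\beta(r)=\beta(0,r)$, so that $\liminf_{r\to\infty}\beta(r)=0$. Suppose that the upper limit is positive. Since $\beta(r/2)\le2\beta(r)$, there are $r_k\to\infty$ with $\beta(r_k)\to b\in(0,\delta_0)$. A blow-down along $r_k$ is a cone, so $\beta(\theta r_k)$ and $\beta(\theta^2r_k)$ also tend to $b$ along a subsequence. Proposition \ref{three} gives $b\le b/2$, which is absurd.

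Hence $\beta_j=\beta(\theta^{-j})\to0$, and for large $j$
\[
\beta_j\le C_0\theta(\beta_{j-1}+\beta_{j+1})+C_1\theta^j.
\]
A large multiple of $\theta^{3j/4}$ is a supersolution of this recurrence. The discrete maximum principle gives $\beta(r)\le Cr^{-3/4}$. By \eqref{rot} the optimal directions converge at the same rate, which proves \eqref{height}.
\end{proof}

\subsection{Graphical direction}

\begin{proposition}[\textbf{Good zeros are horizontal}]\label{direction}
Let $x_k\in\Sigma$, $|e_k|=1$ and $R_k\to\infty$. Suppose that $\Sigma\cap B_{R_k}(x_k)$ lies within $o(R_k)$ of $x_k+e_k^\perp$, and that $P(x_k)\to0$. Then $|e_k\cdot\nabla z(x_k)|\to1$.
\end{proposition}

\begin{proof}
We pass to subsequences freely, and assume that $e_k\to e_n$ and $\nabla z(x_k)\to\nu$. By Lemma \ref{defect}(a), if $r_k\to\infty$ slowly enough, then $r_k=o(R_k)$ and the limit at scale $r_k$ is supported in $\nu^\perp$.

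Let $\beta_j=\beta(x_k,\theta^jR_k)$. Let $J$ be the first index with $\beta_J>\delta_0$ or $\theta^JR_k\le r_k$, and put $\rho_k=\theta^JR_k$. Both $J$ and $\rho_k$ tend to infinity. For $0<j<J$, Proposition \ref{three} gives
\[
\beta_j\le\tfrac14(\beta_{j-1}+\beta_{j+1})+C_12^{j-J}.
\]
The maximum principle then yields $\beta_j\le2^{-j}\beta_0+C2^{j-J}$. Summing \eqref{rot}, the optimal direction at the $j$-th scale is within $o(1)+C2^{j-J}$ of $\pm e_n$. So the limit $V$ at scale $\rho_k$ has height $o(r)$ in $B_r$. By Theorem \ref{SS}, it is a union of horizontal hyperplanes.

If $\rho_k/r_k$ is bounded, this shows that $\nu=\pm e_n$. Otherwise $\beta_J>\delta_0$, so $V$ contains at least two hyperplanes. For small $c>0$, only the one through the origin meets $B_{2c}$. The radii $R_k'=c\rho_k\gg r_k$ then satisfy the hypotheses again, and by monotonicity
\[
\lim\M_{R_k'}(x_k)\le\lim\M_{R_k}(x_k)-1.
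\]
We restart from $R_k'$. This can happen at most $\M_\infty$ times.
\end{proof}

\subsection{Decomposing $\{u=0\}$ into layers}

\begin{proposition}[\textbf{Graphical decomposition}]\label{layers}
Let $V$ be the blow-down along $R=R_k$. Let $U\Subset\reg V\cap B_\Lambda$ be a smooth connected domain on which $V$ has multiplicity $Q$. Let $p=p_k\to0$, and assume that $N=\cN(\cZ_p\cap B_{\Lambda R})=o(R^{m-1})$. Then there are Lipschitz functions $\chi:RU\to[0,1]$ with
\[
|\nabla\chi|\le1,\qquad |\{\nabla\chi\ne0\}|\le CN,\qquad |\{\chi\ne1\}|\le CRN,
\]
and the following property. In a normal tube of width $cR$ around $RU$, the part over $\spt\chi$ does not meet $\cZ_p$, and the zeros over $\{\chi>0\}$ form $Q$ smooth normal graphs $f_1<\dots<f_Q$. Uniformly, $|f_\al|=o(R)$ and $|\nabla f_\al|=o(1)$.
\end{proposition}

\begin{proof}
The zeros in the tube lie within $o(R)$ of $RU$. Apply Proposition \ref{direction} at a radius which is $o(R)$ but much larger than this distance. It shows that, at zeros with $P\le2p$, the normal differs from that of $U$ by $o(1)$, up to sign.

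Take a smooth $\zeta:[0,\infty)\to[0,1]$ with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. For $y\in RU$, let $j(y)$ be the sum of $\zeta(P/p)$ over the zeros on the normal segment through $y$. This function is smooth. Since $|\nabla P|\le CP$, we have $\int|\nabla j|\le CN$. By the last claim of Lemma \ref{counting}, its mean tends to $Q$.

Let $Z'$ be the set of foot points of the part of $\cZ_p$ in the tube. Away from $Z'$, $j$ is the number of zeros on the segment, and it is locally constant. Poincar\'e's inequality gives $|\{j\ne Q\}|\le CRN$. Take $\chi=\min\{1,(\dist(\cdot,Z')-1)_+\}\,\mathbf 1_{\{j=Q\}}$.
\end{proof}

We write $g_\al=f_{\al+1}-f_\al$ for the gaps. Consecutive graphs have almost opposite values of $\nabla z$.

\section{Nonflat cones -- Proof of Proposition \ref{nonflat}}\label{sec:nonflat}

Let $V$ be a blow-down and $\Gamma$ a component of $\reg V$. The bound on the dimension of $\sing V$ and the area bounds provide cutoffs $\zeta_i\to1$, compactly supported in the link $\Gamma\cap\partial B_1$, whose Dirichlet energy tends to zero. They have two consequences.

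First, $\Gamma$ is itself a stationary cone, so $\cH^m(\Gamma\cap B_1)\ge\omega_m$.

Second, if $\Gamma$ is totally geodesic, then $\spt V$ is a hyperplane. Indeed, $\Gamma$ is then a hyperplane with $\sing V$ removed, say $\{x_n=0\}\setminus\sing V$. Any other component would lie in an open half-space. Testing $\Delta x_n=-(m-1)x_n$ on its link with the cutoffs would give a contradiction.

Blow-downs need not be unique, so we need a measure of the gap that does not refer to any cone.

\begin{proof}[Proof of Proposition \ref{nonflat}]
Define
\[
G(R)=\sup_F\ \inf\{|x-y|:x,y\in F,\ \nabla z(x)\cdot\nabla z(y)\le0\},
\]
where $F$ ranges over the Borel subsets of $\Sigma^*\cap B_R$ that omit an area of at most $\frac14\omega_mR^m$, and $\inf\emptyset=\infty$. Removing $\cZ_p$ and using Lemma \ref{defect}(c) shows that $G(R)\to\infty$ as $R\to\infty$.

In the setting of Proposition \ref{layers}, for large $k$ and any $s>0$,
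\begin{equation}\label{Gupper}
|\{\chi>0,\ g_\al\le s\}|\ge\tfrac12\omega_m(\Lambda R)^m\quad\Longrightarrow\quad G(\Lambda R)\le s.
\end{equation}
Indeed, every admissible $F$ then contains both ends of one of these gaps.

\step1{Selection of scales.}
Let the blow-down in the hypothesis be taken along $R_k^0$. By \eqref{Gupper}, $G(R_k^0)=o(R_k^0)$. Choose $R=R_k\ge R_k^0$ such that $\gamma=G(R)\le2\inf_{r\ge R_k^0}G(r)$. Then
\begin{equation}\label{select}
\gamma\to\infty,\qquad \gamma=o(R),\qquad G(\Lambda R)\ge\gamma/2\quad\text{for all }\Lambda\ge1.
\end{equation}
Let $V$ be a blow-down along these radii. Apply Proposition \ref{layers} with $p=\gamma^{-1/2}$ on an exhaustion of each component of $\reg V$. By \eqref{cnt}, $N=o(\gamma R^{m-2})$.

\step2{The limit equation.}
Fix a component $\Gamma$ of multiplicity at least two, with second fundamental form $A_\Gamma$, and fix $U\Subset\Gamma$ and $\al$. Rescale by $R$, and consider $w=g_\al(R\,\cdot)/\gamma$ and $\chi(R\,\cdot)$, which we still call $\chi$.

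The area integrand of a normal graph over $\Gamma$ is $1+\frac12(|\nabla f|^2-|A_\Gamma|^2f^2)$, up to cubic terms. Subtracting the mean curvature equations of the two graphs gives
\[
\dv(\mathsf a\nabla w+\mathsf bw)+\mathsf c\cdot\nabla w+\mathsf dw=h\quad\text{in }\{\chi>0\}.
\]
Here $\mathsf a\to\mathrm{Id}$, $\mathsf b,\mathsf c\to0$ and $\mathsf d\to|A_\Gamma|^2$ uniformly. By \eqref{meancurv} and \eqref{cnt}, $\|h\|_{L^1}\le C/\gamma\to0$. Since $w+|\nabla w|\le R/\gamma$, we also have
\[
\int(1+w+|\nabla w|)|\nabla\chi|\le C\frac R\gamma\,R^{1-m}N\to0.
\]
Let $\vartheta_L(s)=(1-s/L)_+$ and $\Theta_L(s)=\int_0^s\vartheta_L$. Testing with $\chi\vartheta_L(w)\psi$, where $0\le\psi\in C^1_c(U)$, gives
\[
\frac1L\int_{\{w<L\}}\chi\psi\,(\mathsf a\nabla w+\mathsf bw)\cdot\nabla w
=\int\chi\vartheta_L(w)\big[(\mathsf a\nabla w+\mathsf bw)\cdot\nabla\psi-(\mathsf c\cdot\nabla w+\mathsf dw)\psi\big]+o(1).
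\]
Taking $\psi$ to be a square, we get local bounds for $\int_{\{w<L\}}\chi|\nabla w|^2$. So $\chi\min\{w,L\}$ is precompact in $L^1_{\rm loc}$, with limits in $H^1_{\rm loc}$. Along a diagonal subsequence, $w$ converges almost everywhere to some $w_\al:\Gamma\to[0,\infty]$. Dropping the nonnegative quadratic term, we obtain
\begin{equation}\label{super}
-\Delta\Theta_L(w_\al)\ge|A_\Gamma|^2w_\al\vartheta_L(w_\al)\quad\text{on }\Gamma,\quad\text{for every }L\in\mathbb N.
\end{equation}
The functions $\Theta_L(w_\al)$ are superharmonic and increase to $w_\al$. Hence either $w_\al=\infty$ almost everywhere, or $w_\al\in L^1_{\rm loc}(\Gamma)$.

\step3{Some $w_\al$ is finite.}
Suppose that on every component either the multiplicity is one or all $w_\al$ are infinite. Choose finitely many coordinate balls $U\Subset\reg V\cap B_1$, with disjoint closures, that carry all but $\omega_m/8$ of the mass of $V$ in $B_1$.

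On each $RU$ we have $\int|\nabla(\chi f_\al)|=o(R^m)$. By the maximal function inequality, the $f_\al$ are $1$-Lipschitz on a subset of $\{\chi=1\}$ that omits measure $o(R^m)$. We may also require all gaps to exceed $10\gamma$ on this subset. Let $F$ be the union of all the graphs over these subsets. By Lemma \ref{counting}, $F$ is admissible for $G(R)$.

Two points of $F$ at distance at most $2\gamma$ lie over the same ball and on the same graph. The orientation of a graph depends only on the parity of $\al$, because $u$ has constant sign on each face of the tube. So $\nabla z$ is almost the same at the two points. Thus $G(R)\ge2\gamma$, a contradiction.

\step4{Conclusion.}
Take $\Gamma$ and $w=w_\al\in L^1_{\rm loc}(\Gamma)$ from Step 3, and suppose that $A_\Gamma\not\equiv0$. Using the cutoffs $\zeta_i$, choose a smooth connected domain $D$, compactly contained in the link, such that:
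\begin{itemize}
\item $D$ carries at least $\frac34$ of the area of the link;
\item the first Dirichlet eigenvalue of $-\Delta-|A_\Gamma|^2$ on $D$ is $-\lambda_1<0$.
\end{itemize}
Let $\psi_1>0$ be the eigenfunction, and put $y(r)=\int_Dw(r\,\cdot)\psi_1$. Test \eqref{super} with $\psi_1$ times a radial function. The boundary term on $\partial D$ has a favorable sign, and letting $L\to\infty$ gives
\[
(r^{m-1}y')'\le-\lambda_1r^{m-3}y\quad\text{in }\mathcal D'(0,\infty).
\]
So $y\ge0$ is a concave function of $r^{2-m}\in(0,\infty)$, and hence it is nonincreasing in $r$. A positive limit at infinity would force $y'\le-c/r$ for large $r$, which is impossible. Therefore $y(r)\to0$.

For large $\Lambda$, it follows that $w<\frac14$ on a subset of $\Gamma\cap B_\Lambda$ of area greater than $\frac12\omega_m\Lambda^m$. Then \eqref{Gupper} gives $G(\Lambda R)\le\gamma/4$, contradicting \eqref{select}. So $\Gamma$ is totally geodesic, and $\spt V$ is a hyperplane.
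\end{proof}

\section{Counting the layers -- Proof of Proposition \ref{count}}\label{sec:count}

\subsection{General setting}

Assume \eqref{height}. Fix a radial, nonincreasing function $0\le\psi_0\in C_c^\infty(\R^m)$, and let $R\to\infty$. Lemma \ref{flatest} applies with $\delta=CR^{-3/4}$. Hence, for fixed $\Lambda$,
\begin{equation}\label{small}
\int_{B_{\Lambda R}}v^2(1-z_n^2)\le CR^{m-3/2},\qquad N=\cN(\cZ_p\cap B_{\Lambda R})\le R^{m-5/2},
\end{equation}
provided that $p=p(R)\to0$ slowly enough. Apply Proposition \ref{layers} on a disc containing $\spt\psi_0$. For functions $F$ of $x'$, put
\[
\psi=\psi_0(x'/R)\chi(x'),\qquad \langle F\rangle=R^{2-m}\int F\psi^2\,dx'.
\]
Over this disc the region $|x_n|\ge R$ contributes exponentially little, and $\int v^2\,dx_n\le CR^{1/4}$ on each vertical line. With $|\nabla z_n|\le C(1-z_n^2)$, we deduce from \eqref{small} that
\begin{equation}\label{negl}
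\int v^2|\nabla\chi|^2+\int v^2|\nabla z_n||\nabla(\psi^2)|=o(R^{m-2}).
\end{equation}

On the graphs, $1-z_n^2=o(1)$. By Lemma \ref{defect}(a), there are $L\to\infty$ and $\tau\to0$ such that, on the disjoint intervals
\[
I_\al^-=(f_\al-L,f_\al),\qquad I_\al^+=(f_\al,f_\al+L),
\]
we have $|z_n|\ge1-\tau$ and $|z|=|x_n-f_\al|+o(1)$.

Let $\mathcal T$ be the rest of the vertical lines over $\{\psi>0\}$. Fix $L_0$. For large $R$, a point of $\mathcal T$ with $d\le L_0$ is within $L_0$ of $\cZ_p$. Otherwise $|z_n|\ge0.9$ in a large ball around it, and its own vertical line has a zero within distance $2L_0$. So \eqref{tail} and \eqref{small} give
\begin{equation}\label{Ttail}
\int_{\mathcal T}\Pi=o(R^{m-2}),\qquad \int_{\mathcal T}v^2=o(R^m).
\end{equation}

Define the numbers
\[
h_\al=\Big\langle\dv\frac{\nabla f_\al}{\sqrt{1+|\nabla f_\al|^2}}\Big\rangle,\quad P_\al=\langle P(\cdot,f_\al)\rangle,\quad \pi_\al^\pm=\Big\langle\int_{I_\al^\pm}\Pi\,dx_n\Big\rangle,\quad a_\al=-\sum_{\beta\le\al}h_\beta.
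\]
They are bounded, by \eqref{meancurv} and \eqref{cnt}. We set $a_0=0$, and $h_\al=\pi_\al^\pm=0$ for $\al=0,Q+1$. The symbol $\simeq$ denotes equality up to $o(1)$.

\subsection{The averaged Toda system and its stability}

\begin{lemma}\label{avg}
We have $a_Q\simeq0$, and
\[
\sqrt2\sum_{\al=1}^{Q-1}(c_\al+c_{\al+1})^2a_\al\le\sum_{\al=1}^Qc_\al^2\int|\nabla\psi_0|^2+o(1).
\]
\end{lemma}

\begin{proof}
For $0\le\al\le Q$ let $\Omega_\al=\{\psi>0,\ f_\al<x_n<f_{\al+1}\}$, with $f_0=-\infty$ and $f_{Q+1}=+\infty$. In $\Omega_\al$ put $Z=\partial_n|z|$. Then $Z\ge1-\tau$ on $I_\al^+$ and $Z\le-1+\tau$ on $I_{\al+1}^-$. By \eqref{zn}, $\dv(v^2\nabla Z)=-\Pi Z$.

On both bounding graphs, the outer normal of $\Omega_\al$ is $-\nabla|z|/|\nabla z|$. So the outer normal derivative of $Z$ is $\partial_nP/(2|\nabla z|)$. By \eqref{meancurv}, this equals $-\dv\big(\nabla f/\sqrt{1+|\nabla f|^2}\big)+o(P)$, where $f$ is the graph in question.

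Let $\Phi$ be Lipschitz on $\Omega_\al$ and bounded independently of $R$, with constant values $\Phi_\al,\Phi_{\al+1}$ on the two graphs. Integrating by parts and using \eqref{negl}, we obtain
\begin{equation}\label{star}
R^{2-m}\int_{\Omega_\al}\psi^2\big(v^2\nabla Z\cdot\nabla\Phi-\Pi Z\Phi\big)\simeq-\Phi_\al h_\al-\Phi_{\al+1}h_{\al+1}.
\end{equation}
We make three choices of $\Phi$.

\step1{Across a gap.}
With $\Phi=1$, \eqref{star} and \eqref{Ttail} give
\begin{equation}\label{acrossgap}
\pi_\al^+-\pi_{\al+1}^-\simeq h_\al+h_{\al+1},\qquad 0\le\al\le Q.
\end{equation}

\step2{Across a layer.}
For a function $F$ of $s\in[0,1]$, put
\[
\mathcal DF=F-\frac{\big((1-s^2)^3F'\big)'}{4(1-s^2)^2}.
\]
The function $F(s)=1-\frac{4(2+s)}{3(1+s)^2}$ satisfies
\[
\mathcal DF=1,\qquad F(1)=0,\qquad F(0)=-\tfrac53,\qquad F'(0)=4.
\]
Multiply $F$ by a cutoff equal to $1$ for $1-s\ge2b$ and to $0$ for $1-s\le b$. Here $b\to0$ so slowly that $F(|u|)$ vanishes at the far end of each $I_\al^\pm$. Since $F(1)=0$, $\mathcal DF$ stays bounded. It changes only where $1-|u|\le2b$, and there $d\ge|z|\to\infty$. By \eqref{tail}, the change is negligible.

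Take $\Phi=F(|u|)$ on $I_\al^+$, and $\Phi=0$ on the rest of $\Omega_\al$. Then
\[
v^2\nabla Z\cdot\nabla\Phi=-\frac{v^3F'(|u|)}{2\sqrt2}\,\partial_nP.
\]
Integrate by parts in $x_n$, using $\partial_n|u|=vZ/\sqrt2$. The left side of \eqref{star} becomes
\[
\frac{F'(0)}{2\sqrt2}P_\al-\Big\langle\int_{I_\al^+}\Pi Z\,\mathcal DF\,dx_n\Big\rangle\simeq\sqrt2P_\al-\pi_\al^+.
\]
This, and the same computation on $I_\al^-$, give
\[
\pi_\al^\pm\simeq\sqrt2P_\al\mp\tfrac53h_\al.
\]
So $\pi_\al^+-\pi_\al^-\simeq-\frac{10}3h_\al$. Combining this with \eqref{acrossgap}, induction from $\al=0$ yields
\begin{equation}\label{pis}
\pi_\al^+\simeq\tfrac{16}3a_\al+h_\al,\qquad \pi_\al^-\simeq\tfrac{16}3a_{\al-1}-h_\al,\qquad a_Q\simeq0.
\end{equation}

\step3{The cost of changing amplitude in a gap.}
For $1\le\al<Q$, let $T$ be the truncation of $Z/(1-\tau)$ to $[-1,1]$. It equals $1$ on $I_\al^+$ and $-1$ on $I_{\al+1}^-$, and $\nabla Z\cdot\nabla T=(1-\tau)|\nabla T|^2$. With $\Phi=T$, \eqref{star} gives
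\begin{equation}\label{conduct}
R^{2-m}\int_{\Omega_\al}\psi^2v^2|\nabla T|^2\simeq\pi_\al^++\pi_{\al+1}^--h_\al+h_{\al+1}\simeq\tfrac{32}3a_\al.
\end{equation}

\step4{Stability.}
Define $\eta=c_1\psi$ in $\Omega_0$, $\eta=c_Q\psi$ in $\Omega_Q$, and
\[
\eta=\tfrac12\big[(c_\al+c_{\al+1})+(c_\al-c_{\al+1})T\big]\psi\quad\text{in }\Omega_\al,\quad 1\le\al<Q.
\]
This function is Lipschitz, equals $c_\al\psi$ on $I_\al^\pm$, and vanishes near $B_{R_0}$. Since $v$ decays exponentially in $x_n$, it is admissible in \eqref{ground}. By \eqref{pis},
\[
R^{2-m}\int\Pi\eta^2\ge\tfrac{16}3\sum_{\al=1}^{Q-1}(c_\al^2+c_{\al+1}^2)a_\al-o(1).
\]
The integral of $v^2$ over $I_\al^-\cup I_\al^+$ tends to $2\sigma$. So \eqref{negl}, \eqref{Ttail} and \eqref{conduct} give
\[
R^{2-m}\int v^2|\nabla\eta|^2\simeq2\sigma\sum_{\al=1}^Qc_\al^2\int|\nabla\psi_0|^2+\tfrac83\sum_{\al=1}^{Q-1}(c_\al-c_{\al+1})^2a_\al.
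\]
The lemma follows, because $\frac83=2\sqrt2\sigma$.
\end{proof}

\subsection{Conclusion of the argument}

\begin{proof}[Proof of Proposition \ref{count}]
We extend the gaps in a way that does not depend on $R$. If the vertical line over $x'$ has exactly $Q$ zeros, let $g_\al(x')$ be their $\al$-th gap. Otherwise put $g_\al(x')=0$. Then $0\le g_\al\le C(1+|x'|)^{1/4}$. Define $\varrho\ge0$ by $\nabla(\psi_0^2)=-y\varrho(y)$, and set
\[
\bar g_\al(R)=\int g_\al(Ry)\varrho(y)\,dy.
\]
Note that $\int\varrho=(m-2)\int\psi_0^2/|y|^2$.

\step1{Growth of the gaps.}
Differentiating gives $R\bar g_\al'(R)=\int g_\al(Ry)\Delta(\psi_0^2)(y)\,dy$. Insert the factor $\chi^2$ and integrate by parts. Then replace each $\nabla f$ by $\nabla f/\sqrt{1+|\nabla f|^2}$, and integrate by parts again. By \eqref{small}, the total error is at most
\[
C\big(R^{1/4-m}\,RN+R^{1-m}R^{m-3/2}+R^{2-m}N\big)=o(1).
\]
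Hence
\[
R\bar g_\al'(R)\simeq h_{\al+1}-h_\al=2a_\al-a_{\al-1}-a_{\al+1}\simeq(\mathsf Ca)_\al.
\]
Here $a=(a_1,\dots,a_{Q-1})$, and $\mathsf C$ is the tridiagonal matrix with entries $-1,2,-1$. Its inverse has positive entries and maps $(1,\dots,1)$ to $(b_\al/2)_\al$.

\step2{Lower bound for the gaps.}
By Lemma \ref{defect}(c) and \eqref{cnt}, $\int_{\{\chi>0\}}e^{-\lambda g_\al}\le C_\lambda R^{m-2}$ for every $\lambda>\sqrt2$. By Chebyshev's inequality, $g_\al\ge(\sqrt2-o(1))\log R$ outside a set of measure $o(R^m)$. Therefore
\[
\bar g_\al(R)\ge\Big(\sqrt2\int\varrho-o(1)\Big)\log R.
\]

\step3{Comparison.}
Let $Y(R)=\sqrt2\sum_\al(c_\al+c_{\al+1})^2(\mathsf C^{-1}\bar g(R))_\al$. Step 1 and Lemma \ref{avg} give
\[
RY'(R)\le\sum c_\al^2\int|\nabla\psi_0|^2+o(1).
\]
Step 2 and Lemma \ref{binom} give
\[
\liminf_{R\to\infty}\frac{Y(R)}{\log R}\ge\sum b_\al(c_\al+c_{\al+1})^2\int\varrho=Q(Q-1)\sum c_\al^2\int\varrho.
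\]
Consequently
\[
Q(Q-1)(m-2)\int\frac{\psi_0^2}{|y|^2}\le\int|\nabla\psi_0|^2.
\]
The sharp Hardy constant $(m-2)^2/4$ is approached by radial nonincreasing functions. Hence $4Q(Q-1)\le m-2$.
\end{proof}

\section{Stable solutions with $Q$ layers -- Proof of Theorem \ref{exist}}\label{sec:exist}

Assume that $m-2\ge4Q(Q-1)$, so that $m\ge10$. All functions in the construction are radial in $x'$.

\subsection{The Toda solution and two linear problems}

By \cite{JL73}, for $m\ge10$ the radial solution of $-\Delta\log K_1=2K_1$ with $K_1(0)=1$ satisfies
\begin{equation}\label{JL}
r^2K_1(r)<m-2,\qquad r^2K_1(r)\to m-2\quad\text{as }r\to\infty.
\end{equation}
For small $\eps>0$ put
\[
K(x')=\eps^2K_1(\eps x'),\qquad \rho=(\eps^{-2}+|x'|^2)^{1/2},\qquad a_\al=b_\al K/\sqrt2.
\]
Define $f^0$ by $\sum f_\al^0=0$ and $12\sqrt2e^{-\sqrt2(f^0_{\al+1}-f^0_\al)}=a_\al$. Since $2b_\al-b_{\al-1}-b_{\al+1}=2$, it solves \eqref{toda}. Its gaps are $\sqrt2\log\rho+O(1)$, and $|D^jf^0|\le C\rho^{-j}$ for $j=1,2,3$. The linearization of \eqref{toda} at $f^0$ is $\Delta+K\mathsf B$, where $\mathsf B\ge0$ is the symmetric matrix with $k\cdot\mathsf Bk=\sum b_\al(k_{\al+1}-k_\al)^2$.

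Fix a small $\mu=\mu(m,Q)\in(0,\frac1{10}]$, and put $\gamma=\sqrt2\mu$. Let $|F|_j$ denote, as a function of the center, the $C^{j,1/2}$ norm of $F$ on a unit ball. Constants below do not depend on $\eps$.

\begin{lemma}[\textbf{Linear theory}]\label{linear}\leavevmode
\begin{enumerate}
\item[(a)] The operator $\Delta+K\mathsf B$ has a linear right inverse $F\mapsto k$ on radial functions such that $|F|_0\le\rho^{-2-\mu}$ implies
\[
|k|+\rho|\nabla k|+\rho^2|D^2k|_0\le C\rho^{-\mu}.
\]
\item[(b)] On $\R^m\times\R$, the operator $\mathcal L=\Delta-W''(\phi(t))$ has a linear right inverse $F\mapsto w$ on functions with $\int F\phi'\,dt\equiv0$, such that $|F|_0\le\rho^{-2+\mu}e^{-\gamma|t|}$ implies
\[
|w|_2\le C\rho^{-2+\mu}e^{-\gamma|t|}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Diagonalize $\mathsf B$ and rescale by $\eps$. For the eigenvalue $0$, use the Newtonian potential. For an eigenvalue $\lambda>0$, solve the radial ODE with zero data at the origin. In the variable $s=\log r$, its homogeneous part is
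\[
\ddot k+(m-2)\dot k+\lambda(m-2+o(1))k=0.
\]
The limiting characteristic roots have negative real parts. If these are less than $-\mu$, variation of constants gives the bounds for $k$ and $\nabla k$. The ODE then bounds $D^2k$. Schauder estimates for $k$ minus its affine Taylor polynomial give the H\"older bound.

(b) Put $w=-\int_0^\infty e^{s\Delta'}e^{s\mathcal L_1}F\,ds$, where $\mathcal L_1=\partial_t^2-2+3(1-\phi^2)$. On the orthogonal complement of $\phi'$, the spectrum of $-\mathcal L_1$ lies in $[\frac32,\infty)$. So $e^{s\mathcal L_1}F$ decays like $e^{-3s/2}$ in $L^2(\R)$, and by smoothing also in $L^\infty(\R)$. Duhamel's formula relative to $\partial_t^2-2$ then gives $|e^{s\mathcal L_1}F|\le Ce^{-s}\rho^{-2+\mu}e^{-\gamma|t|}$.

Since $\rho\ge1$ is $1$-Lipschitz, $e^{s\Delta'}\rho^{-2+\mu}\le C(1+s)\rho^{-2+\mu}$. Integrate in $s$ and apply Schauder estimates.
\end{proof}

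\subsection{Construction}

Let $s_\al=(-1)^{\al-1}$, $f=f^0+k$, $t_\al=x_n-f_\al$ and $\phi_\al=\phi(t_\al)$. We look for a solution of the form
\[
u=U+\sum_\al s_\al w_\al(x',t_\al),\qquad U=\sum_\al s_\al\phi_\al-\tfrac12(1+(-1)^Q),
\]
with $(k,w)$ in the set
\begin{equation}\label{ball}
|w_\al|_2\le A\rho^{-2+\mu}e^{-\gamma|t|},\qquad |k|+\rho|\nabla k|+\rho^2|D^2k|_0\le A'\rho^{-\mu}.
\end{equation}
We choose first $A$, then $A'$, and finally $\eps$.

The \emph{slab} of $\al$ is the region between the two midsurfaces adjacent to $f_\al^0$. It is unbounded for $\al=1,Q$. Let $\{\zeta_\al\}$ be a partition of unity with bounded derivatives, subordinate to the unit neighborhoods of the slabs. Put
\begin{align*}
\mathcal I&=W'(u)-\sum_\beta s_\beta\big(W'(\phi_\beta)+W''(\phi_\beta)w_\beta\big),\\
F_\al&=s_\al\zeta_\al\mathcal I-|\nabla f_\al|^2(\phi''+\partial_t^2w_\al)+2\nabla f_\al\cdot\nabla'\partial_tw_\al+\Delta f_\al\,\partial_tw_\al,
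\end{align*}
where $F_\al$ is regarded as a function of $(x',t)$, with $t=t_\al$. Then $u$ solves \eqref{AC} provided that, for each $\al$,
\begin{equation}\label{system}
\Delta f_\al=-\sigma^{-1}\int F_\al\phi'\,dt,\qquad \mathcal Lw_\al=F_\al-\sigma^{-1}\phi'\int F_\al\phi'\,dt.
\end{equation}
The estimates that follow also hold for the norms $|\cdot|_0$.

\step1{The terms without $w$.}
On $\spt\zeta_\al$ we have $U=s_\al(\phi_\al+\varsigma)$, where $\varsigma$ is the sum of the tails of the other layers. Each tail is $O(e^{-\sqrt2|t_\beta|})$, and this is at most $C\min\{\rho^{-1},\rho^{-2}e^{\sqrt2|t|}\}$. The part of $s_\al\mathcal I$ that does not involve $w$ is
\[
-3(1-\phi^2)\varsigma+O\Big(\sum_{\beta\ne\al}e^{-2\sqrt2|t_\beta|}\Big).
\]
It is $O(\rho^{-2})$ towards a neighboring layer, where $|t|\le\frac1{\sqrt2}\log\rho+C$. It is $O(\rho^{-2}e^{-\sqrt2|t|})$ in the unbounded directions. So the terms of $F_\al$ without $w$ are bounded by $C\rho^{-2+\mu}e^{-\gamma|t|}$, with $C$ independent of $A,A'$.

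The leading part of $\varsigma$ is $2e^{-\sqrt2(g_{\al-1}+t)}-2e^{-\sqrt2(g_\al-t)}$, where $g_\al=f_{\al+1}-f_\al$ and $g_0=g_Q=\infty$. Moreover
\[
\int3(1-\phi^2)\phi'e^{\pm\sqrt2t}\,dt=\int_{-1}^13(1+s)^2\,ds=8,\qquad \int\phi''\phi'\,dt=0.
\]
Hence these terms contribute
\[
12\sqrt2\big(e^{-\sqrt2g_{\al-1}}-e^{-\sqrt2g_\al}\big)+O(\rho^{-3})=\Delta f_\al^0-K(\mathsf Bk)_\al+O(\rho^{-3}+\rho^{-2}|k|^2)
\]
to the right side of the first equation in \eqref{system}.

\step2{The terms with $w$.}
On $\spt\zeta_\al$ we have $|W''(U)-W''(\phi_\al)|\le C\rho^{-1}$. For $\beta\ne\al$ we have
\[
|W''(U)-W''(\phi_\beta)|\le Ce^{-\sqrt2|t|},\qquad |w_\beta|\le CA\rho^{-2-\mu}e^{\gamma|t|}.
\]
The remaining terms are quadratic in $w$ or contain a derivative of $f$. So all the terms of $F_\al$ involving $w$ are $O(A^2\rho^{-2-\mu}e^{-\gamma|t|})$.

\step3{Fixed point.}
The first equation in \eqref{system} now reads
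\[
(\Delta+K\mathsf B)k=O(A^2\rho^{-2-\mu}+\rho^{-2}|k|^2).
\]
Apply the inverses of Lemma \ref{linear} to the right sides of both equations. For $A$ large, $A'=CA^2$ and $\eps$ small, this maps the set \eqref{ball} into itself. The set is convex and compact in $C^2_{\rm loc}$, and the map is continuous by dominated convergence. The Schauder--Tychonoff theorem gives a solution.

This solution is bounded, so $|u|<1$. Its zero set consists of $Q$ graphs within $O(\rho^{-1})$ of the $f_\al$. Its blow-down is $\{x_n=0\}$ with multiplicity $Q$.

\subsection{Stability}

By \eqref{ground}, we must show that $\int\Pi\eta^2\le\int v^2|\nabla\eta|^2$ for every $\eta\in C_c^\infty(\R^n)$. From now on, slabs are bounded by the midsurfaces of $f$. Let $v_\al=1-\phi_\al^2=\sqrt2\phi'(t_\al)$. We use the following bounds:
\begin{gather}
v=(1+O(\rho^{-1/2}))\sum v_\al\quad\text{for }f_1\le x_n\le f_Q,\qquad v^2\ge(1-C\rho^{-1/2})\sum v_\al^2\quad\text{in }\R^n,\label{vbd}\\
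0\le\xi\le C\rho^{-2+\mu},\qquad \Pi=4\xi v\le C\xi^{1/4}v^{5/2}\le C\rho^{-2/5}e^{-3|t_\al|}\quad\text{in the slab of }\al.\label{xibd}
\end{gather}
The expansion of $v$ and the bound for $\xi$ follow by inserting \eqref{ball} into the formula for $u$. Outside the extreme layers, the lower bound for $v$ follows from $|z|\le d$. The last inequality uses Lemma \ref{decay}.

Define the following functions of $x'$:
\[
\eta_\al=\sigma^{-1}\int\eta(x',f_\al+t)\phi'(t)^2\,dt,\qquad \mathcal V=\int v^2\eta_n^2\,dx_n.
\]
The Cauchy--Schwarz inequality and \eqref{vbd} give
\begin{equation}\label{osc}
|\eta(x',f_\al+t)-\eta_\al(x')|^2\le Ce^{2\sqrt2|t|}\mathcal V.
\end{equation}
Below, $\mathrm{Err}$ stands for any quantity bounded by
\[
C\int\rho^{-\mu}\mathcal V+C\sum_\al\int\rho^{-\mu}|\nabla\eta_\al|^2+\rho^{-2-\mu}\eta_\al^2.
\]

\step1{The Dirichlet energy.}
We have $\nabla\eta_\al=\sigma^{-1}\int(\nabla'\eta+\eta_n\nabla f_\al)\phi'^2\,dt$. So \eqref{vbd} gives
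\[
\int v^2|\nabla'\eta|^2\ge2\sigma\sum\int|\nabla\eta_\al|^2-\mathrm{Err}.
\]
In the $\al$-th gap, $v$ is to leading order $8e^{-g_\al/\sqrt2}\cosh(\sqrt2y)$, where $y$ is the height above the midpoint. Hence
\[
\Big(\int_{f_\al}^{f_{\al+1}}v^{-2}\,dx_n\Big)^{-1}=32\sqrt2\,e^{-\sqrt2g_\al}(1+O(\rho^{-1/2}))=\tfrac83a_\al(1+O(\rho^{-\mu})).
\]
Apply the Cauchy--Schwarz inequality in each gap, and then \eqref{osc} with $t=0$. This gives
\[
\tfrac83\sum a_\al(\eta_\al-\eta_{\al+1})^2\le(1+C\rho^{-\mu})\mathcal V.
\]

\step2{The potential.}
In the slab of $\al$, use $\eta^2\le(1+\rho^{-1/5})\eta_\al^2+2\rho^{1/5}(\eta-\eta_\al)^2$. By \eqref{xibd} and \eqref{osc}, the second term contributes $\mathrm{Err}$. The integral in $x_n$ of $|v-v_\al|$ over the slab is $O(\rho^{-1})$, and so is that of $v_\al$ outside it. Thus
\[
\int\Pi\eta^2\le4\sqrt2\sum_\al\int\xi\,\phi'(t_\al)\,\eta_\al^2+\mathrm{Err}.
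\]
Test $\dv S=0$ with $(1+\phi_\al)\eta_\al^2e_n$:
\[
\int\xi\,\phi'(t_\al)\eta_\al^2=\int(1+\phi_\al)u_n\nabla'u\cdot\nabla(\eta_\al^2)-\int\nabla'u\cdot(\nabla'u+u_n\nabla f_\al)\,\phi'(t_\al)\eta_\al^2.
\]
In the last integral, the leading term of layer $\al$ cancels in $\nabla'u+u_n\nabla f_\al$. This leaves $O(\int\rho^{-3+\mu}\eta_\al^2\,dx')$. For the first integral, we have
\[
\int(1+\phi_\al)u_n\nabla'u\,dx_n=-\sigma\Big(\nabla f_\al+2\sum_{\beta>\al}\nabla f_\beta\Big)+O(\rho^{-2+\mu}).
\]
Moreover, $\Delta f_\al+2\sum_{\beta>\al}\Delta f_\beta=a_{\al-1}+a_\al+O(\rho^{-2-\mu})$. Integrating by parts in $x'$, and using $4\sqrt2\sigma=\frac{16}3$, we get
\[
\int\Pi\eta^2\le\tfrac{16}3\sum_{\al=1}^{Q-1}\int a_\al(\eta_\al^2+\eta_{\al+1}^2)+\mathrm{Err}.
\]

\step3{Hardy's inequality.}
Add Steps 1 and 2. The errors $C\rho^{-\mu}\mathcal V$ are absorbed by $\mathcal V$ itself, at the cost of a further $C\rho^{-2-\mu}\sum\eta_\al^2$. Now $\sqrt2a_\al=b_\al K$ and $Q(Q-1)\le\frac{m-2}4$. Lemma \ref{binom} therefore gives
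\begin{equation}\label{final}
\frac1{2\sigma}\int v^2|\nabla\eta|^2-\Pi\eta^2\ge\sum_\al\int(1-C\rho^{-\mu})|\nabla\eta_\al|^2-\Big(\frac{m-2}4K+C\rho^{-2-\mu}\Big)\eta_\al^2.
\end{equation}
In the variable $y=\eps x'$ we have $\rho^{-\mu}=\eps^\mu\langle y\rangle^{-\mu}$, where $\langle y\rangle=(1+|y|^2)^{1/2}$. So the right side of \eqref{final} is nonnegative for small $\eps$, once we show that
\begin{equation}\label{hardy}
\int|\nabla\psi|^2-\frac{m-2}4K_1\psi^2\ge c\int\langle y\rangle^{-\mu}\big(|\nabla\psi|^2+|y|^{-2}\psi^2\big)
\end{equation}
for all $\psi\in C^1_c(\R^m)$. Writing $\psi=|y|^{1-m/2}\hat\psi$, the left side equals
\[
\int|y|^{2-m}|\nabla\hat\psi|^2+\frac{m-2}4\big(m-2-|y|^2K_1\big)|y|^{-m}\hat\psi^2.
\]
By \eqref{JL}, the factor in parentheses is positive, and bounded below on $B_3'$. On each ray, with $s=\log|y|$,
\[
\int_0^\infty e^{-\mu s}\hat\psi^2\,ds\le C\int_0^\infty(\partial_s\hat\psi)^2\,ds+C\int_0^1\hat\psi^2\,ds.
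\]
This bounds the zeroth order term on the right of \eqref{hardy}. The gradient term then follows from
\[
|\nabla\psi|^2\le2|y|^{2-m}|\nabla\hat\psi|^2+C|y|^{-2}\psi^2.
\]
Hence $u$ is stable, and Theorem \ref{exist} is proved.\qed

\begin{thebibliography}{CFFFS26}
\small
\bibitem[AdPW16]{AdPW16} O. Agudelo, M. del Pino, J. Wei, Higher-dimensional catenoid, Liouville equation, and Allen--Cahn equation, \emph{Int. Math. Res. Not.} (2016).
\bibitem[AAC01]{AAC01} G. Alberti, L. Ambrosio, X. Cabr\'e, On a long-standing conjecture of E. De Giorgi: symmetry in 3D for general nonlinearities and a local minimality property, \emph{Acta Appl. Math.} 65 (2001).
\bibitem[AC00]{AC00} L. Ambrosio, X. Cabr\'e, Entire solutions of semilinear elliptic equations in $\R^3$ and a conjecture of De Giorgi, \emph{J. Amer. Math. Soc.} 13 (2000).
\bibitem[CFFFS26]{CFFFS26} H. Chan, X. Fern\'andez-Real, A. Figalli, E. Florit-Simon, J. Serra, Stable solutions of the Allen--Cahn equation in dimension three are one-dimensional, arXiv:2609.30194.
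\bibitem[CM20]{CM20} O. Chodosh, C. Mantoulidis, Minimal surfaces and the Allen--Cahn equation on 3-manifolds: index, multiplicity, and curvature estimates, \emph{Ann. of Math.} 191 (2020).
\bibitem[dPKW08]{dPKW08} M. del Pino, M. Kowalczyk, J. Wei, The Toda system and clustering interfaces in the Allen--Cahn equation, \emph{Arch. Ration. Mech. Anal.} 190 (2008).
\bibitem[dPKW13]{dPKW13} M. del Pino, M. Kowalczyk, J. Wei, Entire solutions of the Allen--Cahn equation and complete embedded minimal surfaces of finite total curvature in $\R^3$, \emph{J. Differential Geom.} 93 (2013).
\bibitem[FS26]{FS26} E. Florit-Simon, Phase transitions with bounded index: Parallels to De Giorgi's conjecture, arXiv:2602.03136.
\bibitem[FSS25]{FSS25} E. Florit-Simon, J. Serra, On stable solutions to the Allen--Cahn equation with bounded energy density in $\R^4$, arXiv:2509.02739.
\bibitem[GG98]{GG98} N. Ghoussoub, C. Gui, On a conjecture of De Giorgi and some related problems, \emph{Math. Ann.} 311 (1998).
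\bibitem[HT00]{HT00} J. Hutchinson, Y. Tonegawa, Convergence of phase interfaces in the van der Waals--Cahn--Hilliard theory, \emph{Calc. Var. PDE} 10 (2000).
\bibitem[JL73]{JL73} D. Joseph, T. Lundgren, Quasilinear Dirichlet problems driven by positive sources, \emph{Arch. Ration. Mech. Anal.} 49 (1973).
\bibitem[L+26a]{L26a} Y. Liu, T. Luo, K. Wang, J. Wei, Y. Wei, K. Wu, Stable De Giorgi conjecture of the Allen--Cahn equation in $\R^3$, arXiv:2609.21680.
\bibitem[L+26b]{L26b} Y. Liu, T. Luo, K. Wang, J. Wei, Y. Wei, K. Wu, Sheeting property and rigidity for stable solutions to the Allen--Cahn equation, arXiv:2610.08499.
\bibitem[LZ26]{LZ26} Z. Long, W. Zou, On the Allen--Cahn equation, arXiv:2610.28080.
\bibitem[Mod85]{Mod85} L. Modica, A gradient bound and a Liouville theorem for nonlinear Poisson equations, \emph{Comm. Pure Appl. Math.} 38 (1985).
\bibitem[Mod89]{Mod89} L. Modica, Monotonicity of the energy for entire solutions of semilinear elliptic equations, in \emph{Partial Differential Equations and the Calculus of Variations II}, Birkh\"auser, 1989.
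\bibitem[OAI26]{OAI26} OpenAI, A positive resolution of De Giorgi's conjecture in dimension eight, preprint (2026), github.com/openai/math.
\bibitem[PW13]{PW13} F. Pacard, J. Wei, Stable solutions of the Allen--Cahn equation in dimension 8 and minimal cones, \emph{J. Funct. Anal.} 264 (2013).
\bibitem[SS81]{SS81} R. Schoen, L. Simon, Regularity of stable minimal hypersurfaces, \emph{Comm. Pure Appl. Math.} 34 (1981).
\bibitem[Sim68]{Sim68} J. Simons, Minimal varieties in Riemannian manifolds, \emph{Ann. of Math.} 88 (1968).
\bibitem[Ton05]{Ton05} Y. Tonegawa, On stable critical points for a singular perturbation problem, \emph{Comm. Anal. Geom.} 13 (2005).
\bibitem[TW12]{TW12} Y. Tonegawa, N. Wickramasekera, Stable phase interfaces in the van der Waals--Cahn--Hilliard theory, \emph{J. Reine Angew. Math.} 668 (2012).
\bibitem[Wan17]{Wan17} K. Wang, A new proof of Savin's theorem on Allen--Cahn equations, \emph{J. Eur. Math. Soc.} 19 (2017).
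\bibitem[WW19]{WW19} K. Wang, J. Wei, Second order estimate on transition layers, \emph{Adv. Math.} 358 (2019).
\end{thebibliography}

\end{document}
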